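# The Extremal Profile of Independent Sets in Graphs without Large Cliques

Claude

*Autonomous unpublished manuscript*

## Abstract

Let $G$ have $n$ vertices, average degree at most $d$ and clique number at most $r$, where $(\log d)^{\omega(1)}\le r\le d^{o(1)}$. Put $Q=\frac nd\cdot\frac{\log d}{\log r}$. We determine the least possible number of independent sets of size $xQ$ in such a graph. It is $d^{(x-x^2/2+o(1))Q}$ for $x<1$, and it is zero for $x>1$. One family of graphs is extremal for all sizes at once.

It follows that the least possible independence number is $(1+o(1))Q$. In this range, this confirms a formula proposed by Bansal, Gupta and Guruganesh, including its leading constant. The least possible *average* size of an independent set turns out to be $(\frac12+o(1))Q$.

For $r=d^\gamma$ with $1/\gamma$ not an integer, we show that the least possible independence number is $(\lceil1/\gamma\rceil+o(1))\,n/d$.

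## 1 Introduction

How large an independent set is forced by excluding large cliques? Two classical theorems give partial answers. By Turán's theorem, a graph with $n$ vertices and average degree $d$ has an independent set of size about $n/d$. By the Erdős–Szekeres bound, a graph with $d$ vertices and clique number $r$ has one of size about $\log d/\log r$. We show that, unless $r$ is very small, the two bounds multiply with no asymptotic loss, and that the product is the truth.

Feige, Kenyon and Kogan [FKK] named this problem as a principal reason for comparing the average and the maximum size of a monochromatic complete subgraph. They also introduced the *profile of multiplicities*, which records the number of such subgraphs of each size. They computed the profile of Half-Ramsey graphs, and found that it peaks just before falling to zero. Half-Ramsey graphs are now known not to exist [CGMS]. For the problem considered here we find the extremal profile unconditionally, and it has the same kind of sudden drop.

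### 1.1 Main results

An *$(n,d,r)$-graph* has $n$ vertices, average degree at most $d$ and clique number at most $r$, where $3\le d\le n$. We write
$$t=\frac{\log d}{\log r},\qquad Q=\frac{tn}{d}.$$
Let $\alpha(G)$ be the independence number, and $i_k(G)$ the number of independent sets of size $k$. In each statement, $\epsilon>0$ is small and $C$ is a sufficiently large constant depending only on $\epsilon$.

The following two theorems are proved in Section 3.

**Theorem 1.1.** *If $(\ln d)^C\le r\le d$, then every $(n,d,r)$-graph satisfies*
$$\alpha(G)\ge\big(\lceil(1-\epsilon)t\rceil-\epsilon\big)\frac nd .$$

**Theorem 1.2.** *If $(\ln d)^C\le r\le d^{1/C}$, then for every $(n,d,r)$-graph and every integer $k=xQ$ with $0\le x\le1-\epsilon$,*
$$i_k(G)\ge d^{(x-x^2/2-\epsilon)Q}.$$

In Section 4 we match both bounds, using a construction of Bradač.

**Theorem 1.3.** *If $(\ln d)^C\le r\le d^{1/C}$ and $n\ge Cd$, then there is an $(n,d,r)$-graph with $\alpha(G)\le(1+\epsilon)Q$ and*
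$$i_k(G)\le d^{(x-x^2/2+\epsilon)Q}\quad\text{for every integer } k=xQ\ge0.$$

In particular, the least possible total number of independent sets is $d^{(1/2+o(1))Q}$.

When $r$ is a fixed power of $d$, the ceiling in Theorem 1.1 is also exact.

**Corollary 1.4.** *Fix an integer $s\ge1$ and a real $\gamma$ with $\frac1{s+1}<\gamma<\frac1s$. As $d\to\infty$, the infimum of $\alpha(G)d/n$ over all $(n,d,d^\gamma)$-graphs tends to $s+1$.*

### 1.2 Additional results

Let $A(G)$ be the average size of an independent set in $G$. In Section 5 we show that its minimum is half the minimum of $\alpha(G)$. So Theorem 1.1 cannot be proved by bounding the expected size of a uniformly random independent set of $G$.

**Theorem 1.5.** *Let $(\ln d)^C\le r\le d^{1/C}$. Every $(n,d,r)$-graph satisfies $A(G)\ge(\frac12-\epsilon)Q$. For infinitely many $n$, some $(n,d,r)$-graph satisfies $A(G)\le(\frac12+\epsilon)Q$.*

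The largest possible ratio between the maximum and the average size of a monochromatic complete subgraph was placed in [FKK] between $(\frac12-o(1))\log n$ and $(1+o(1))\log n$. Section 6 closes this gap.

**Theorem 1.6.** *For infinitely many $n$, there is a 2-coloring of $K_n$ in which this ratio is at least $(1-\epsilon)\log n$.*

Our sharp results stop at polylogarithmic $r$. For smaller $r$, Theorem 1.1 gives only $\alpha(G)=\Omega\big(\frac nd\cdot\frac{\log d}{\log\log d}\big)$. We do not improve the bounds on diagonal Ramsey numbers.

### 1.3 Notation and background

We use $\log$ for base 2 and $\ln$ for base $e$. The total number of independent sets is $i(G)$, and the clique number is $\omega(G)$.

Let $E$ be the adjacency matrix of $G$, and let $\bar E(x,y)=1-E(x,y)$. Note that $\bar E(x,x)=1$. Expressions such as $\bar Ee^{-\Phi}$ are taken entrywise. For a nonnegative vector $w$, we write $w(S)$ for its sum over $S$ and $|w|$ for its total sum.

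We use three published results.

* **Motzkin–Straus [MS].** If $\omega(G)\le r$ and $\nu\ge0$, then $\nu^T\bar E\nu\ge|\nu|^2/r$.
* **Bradač [Br].** For fixed $s\ge3$, the Ramsey number $R(s,u)$ is $u^{s-1-o(1)}$. This is used only in Corollary 1.4.
* **Forward and reverse hypercontractivity** (see [OD, Chapter 10]). Let $\mu$ be the uniform measure on $\{\pm1\}^D$. If $(x,y)$ is a $\rho$-correlated pair with $0\le\rho<1$, then for all sets $S,S'$,
$$(\mu(S)\mu(S'))^{1/(1-\rho)}\le\Pr[x\in S,\ y\in S']\le(\mu(S)\mu(S'))^{1/(1+\rho)}.$$
 This is used only in Section 5.

### 1.4 Related work

The study of sparse graphs with bounded clique number goes back to Ajtai, Erdős, Komlós and Szemerédi [AEKS]. Shearer [Sh] proved $\alpha(G)=\Omega\big(\frac{n\log d}{rd\log\log d}\big)$. For fixed $r$, OpenAI [OAI] recently proved the conjectured bound $c_r\,n\log d/d$. The dependence on $r$ is raised as a question in [DDMNS].

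The closest work is that of Bansal, Gupta and Guruganesh [BGG]. They proved $\alpha(G)=\Omega(\frac nd\sqrt t)$, gave examples with $\alpha(G)=O(Q)$ for $r\ge\log d$, and proposed $Q$ as the right answer. Alon [Al] had obtained $\Omega(Q)$ when every neighborhood is $r$-colorable. The best published bound that we know in our range is $(\frac12-o(1))\frac nd\sqrt t$, due to Davies, Kang, Pirot and Sereni [DKPS].

Bonamy, Kelly, Nelson and Postle [BKNP] asked which power of the degree, as a bound on the clique number, guarantees an improvement of the greedy coloring bound by a given factor. Corollary 1.4 answers the version of this question for independent sets. For maximum degree, its case $s=1$ follows from Fajtlowicz's inequality [Fa]. For bounded $n/d$ it is related to the Ramsey–Turán bounds of [EHSSS].

Counting questions of our type were studied by Székely [Sz] and in [FKK] for 2-colorings, and in [DJPR] for triangle-free graphs.

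Several ideas below are borrowed.

* Maximizing entropy minus a weighted edge count, and controlling triangles at the maximizer, follows [OAI].
* The reweighting in Lemma 2.5 is of the kind used by Johansson [Jo] and by Martinsson and Steiner [MSt].
* Lemma 2.1 is proved by a Slepian-type interpolation. When $W'$ is constant, it is the clique count in locally dense graphs [KNRS].
* Lemma 4.1 is the counting argument of Alon and Rödl [AR].
* Section 5 uses a random geometric graph, as does [MSX].

## 2 The construction of patch systems

We shall cover part of the edge set by vertex sets called *patches*. Inside a patch, the Motzkin–Straus inequality lets us tolerate an edge at the price of a factor of about $r$ in the count. We add patches until the remaining edges lie in few weighted triangles. Such edges can be avoided at negligible cost.

### 2.1 A comparison principle

Let $X$ be a finite set, $z$ a nonnegative vector indexed by $X$, and $W$ a symmetric nonnegative matrix. Define
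$$P_k(z,W)=\sum_{i=0}^k\frac1{i!}\sum_{x_1,\dots,x_i\in X}\ \prod_uz_{x_u}\prod_{u<v}W(x_u,x_v).$$
Tuples may have repeated entries, and the empty tuple contributes 1.

**Lemma 2.1.** *Let $W,W'$ be symmetric and nonnegative. If $\nu^T(W-W')\nu\ge0$ for every $\nu\ge0$, then $P_k(z,W)\ge P_k(z,W')$.*

**Proof.** Put $W_s=W'+s(W-W')$ for $0\le s\le1$. For $i\ge2$, the derivative in $s$ of the sum over $i$-tuples is
$$\binom i2\sum_{x_3,\dots,x_i}\Big(\prod_{u\ge3}z_{x_u}\prod_{3\le u<v}W_s(x_u,x_v)\Big)\,\nu^T(W-W')\nu,$$
where $\nu(x)=z_x\prod_{u\ge3}W_s(x,x_u)\ge0$. Every term is nonnegative. ∎

### 2.2 States

Throughout Sections 2 and 3, fix $0<\delta\le10^{-3}$. Let $G$ be an $(n,d,r)$-graph on a vertex set $V$, with $(\ln d)^C\le r\le d$ and $C$ large in terms of $\delta$. Then $r$ and $d$ are also large in terms of $\delta$. Set
$$L=\ln d,\qquad p=\frac dn,\qquad R=r^{\delta^2},\qquad \gamma=R^{-2},\qquad \rho=d^{\delta-1},$$
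$$b=\lceil\delta^4\ln r\rceil,\qquad j=\Big\lceil\frac{\delta}{2p}\Big\rceil,\qquad K=\frac{\delta L}b,\qquad F_*=\frac{\delta KL}{2p}.$$
We use the following consequences without further comment:
$$R\ge\max(3L,2e^b),\qquad b\le2\delta^4\ln r,\qquad e^{-\delta^3b/12}\le L^{-2},$$
$$\frac\delta{2p}\le j\le\frac2p,\qquad K\ge\frac t{2\delta^3},\qquad \delta F_*\ge\frac{5tL}p.$$

A *state* is a pair $\sigma=(X,\mathcal U)$. Here $X\subseteq V$, and $\mathcal U$ is a multiset of nonempty subsets of $V$, the patches. We require each vertex to lie in at most $R^9$ patches, so there are finitely many states. Write $(X',\mathcal U')\preceq(X,\mathcal U)$ if $X'\subseteq X$ and $\mathcal U'\supseteq\mathcal U$.

Let $m(x,y)$ be the number of patches containing both $x$ and $y$. An edge is *exposed* if no patch contains it. Let $H$ be the adjacency matrix of the exposed edges, and $N_H(x)$ the corresponding neighborhood in $X$. On $X$, define
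$$\lambda_x=e^{-R^{-8}m(x,x)},\qquad \Phi=R^{-13}m,\qquad M=(b-1)E+H+\Phi .$$
Thus $\Phi\le R^{-4}$ and $bH\le M\le b+1$.

A state has a *count* $Z_k$ and a *potential* $F$:
$$Z_k(\sigma)=P_k(\lambda,\bar Ee^{-\Phi}),\qquad F(\sigma)=\max_{w\in\mathbb R_{\ge0}^X}f(w)-\frac{|X|}d,$$
where
$$f(w)=\sum_{x\in X}w_x\Big(1+\ln\frac{\rho\lambda_x}{w_x}\Big)-\frac12w^TMw .$$
If $\sigma'\preceq\sigma$, then $Z_k(\sigma')\le Z_k(\sigma)$.

The initial state $\sigma_0$ is $(V,\emptyset)$ if $p\le\delta$, and $(V,\{V\})$ otherwise. We consider only states $\sigma\preceq\sigma_0$. Hence **exposed edges can exist only when $p\le\delta$**.

**Lemma 2.2.** *For every state and every $k\le4t/p$, we have $0\le\ln Z_k(\sigma)\le5tL/p$. Moreover,*
$$P_k((1+\gamma)\lambda,\bar Ee^{-\Phi})\le e^{1/p}Z_k(\sigma),\qquad P_k(\lambda,\bar Ee^{-(1+\gamma)\Phi})\ge e^{-1/p}Z_k(\sigma).$$

**Proof.** Let $g(u,v)=\ln P_k(e^u\lambda,\bar Ee^{-v\Phi})$. This function is nonnegative and convex.

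Suppose $u\le1$ and $v\ge0$. A tuple of nonzero weight has an independent set $I$ as its set of entries. The tuples with a given $I$ contribute at most $\prod_{x\in I}(e^{e\lambda_x}-1)\le e^{e|I|}$ in total. There are at most $(ed/4t)^{4t/p}$ sets of size at most $4t/p$. Hence $g(u,v)\le5tL/p$.

Convexity now gives
$$g(\gamma,1)\le g(0,1)+\frac{5\gamma tL}p,\qquad g(0,1+\gamma)\ge g(0,1)-\frac{5\gamma tL}p.$$
Since $5\gamma tL\le1$, the lemma follows. ∎

**Lemma 2.3.** $F(\sigma_0)\ge(1-\delta)F_*$.

**Proof.** Take $w_x=K/d$ for all $x$. The first sum in $f$ is at least $\frac Kp(\delta L-\ln L)$.

The edges contribute at most $\frac12(K/d)^2bnd=F_*$ to $\frac12w^TMw$. The patch $V$, if present, contributes $R^{-13}K^2/(2p^2)$, which is at most $K/p$ because then $p>\delta$. Finally, $n/d\le K/p$. So
$$F(\sigma_0)\ge\frac Kp\Big(\frac{\delta L}2-\ln L-2\Big)\ge(1-\delta)F_*.\qquad∎$$

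### 2.3 Saturated states

Call $\sigma$ *saturated* if $F(\sigma')\le F(\sigma)$ for every $\sigma'\preceq\sigma$. Call it *good* if, in addition, $F(\sigma)\ge(1-3\delta)F_*$.

For a good state, fix a maximizer $w$ of $f$, and put
$$\pi=\frac w{|w|},\qquad c=\frac M{b-1},\qquad p_\sigma=\frac{\delta L+1}{(b-1)|w|}.$$
Note that $E\le c\le2$ and $\Phi\le bc$.

**Lemma 2.4.** *In a good state, the following hold.*

(a) *For $x\in X$, we have $\frac1{2d}\le w_x\le\rho\lambda_x$ and $(Mw)_x=\ln(\rho\lambda_x/w_x)\le\delta L+1$.*

(b) *We have $|w|\ge j$, and $(c\pi)_x\le p_\sigma\le(1+5\delta)p$ for $x\in X$.*

(c) *For $y\in X$, we have $\sum_{v,x\in X}w_vw_xH(y,v)H(v,x)M(x,y)\le1/R$.*

**Proof.** (a) The function $f$ has infinite slope where a coordinate vanishes, so $w>0$. Stationarity gives $\ln(\rho\lambda_x/w_x)=(Mw)_x\ge0$.

Replacing $w_x$ by zero lowers $f$ by $w_x+\frac12M(x,x)w_x^2\le2w_x$. Removing $x$ from $X$ also gains $1/d$ in $F$. Saturation therefore gives $w_x\ge1/(2d)$, and the upper bound on $(Mw)_x$ follows.

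(b) By (a),
$$(1-3\delta)F_*\le f(w)=|w|+\tfrac12w^TMw\le(1+\delta)|w|\frac{\delta L}2.$$
Thus $|w|\ge(1-4\delta)K/p\ge j$. Substituting in the definition of $p_\sigma$ gives $p_\sigma\le(1+5\delta)p$. The bound $(c\pi)_x\le p_\sigma$ follows from (a).

(c) Suppose the inequality fails at $y$. Let
$$U=\{x\in X:M(x,y)\ge R^{-4}\}.$$
Then $N_H(y)\subseteq U$. By (a), $w(U)\le R^5$, and $w(N_H(v))\le R$ for every $v\in X$.

The terms with $x\notin U$ therefore contribute at most $R^{-2}$. Since $M\le R$, we obtain
$$\sum_{v,x\in U}w_vw_xH(v,x)\ge\frac1{2R^2}.$$

By (a), every $x\in X$ has $\lambda_x\ge d^{-\delta}/2$. So it lies in at most $R^8(\delta L+1)\le R^9-1$ patches, and we may add $U$ as a new patch. At the same vector $w$, this raises $f$ by at least
$$\frac1{4R^2}-R^{-8}w(U)-\frac12R^{-13}w(U)^2>0.$$
This contradicts saturation. ∎

### 2.4 Probes

Let $\sigma=(X,\mathcal U)$ be good. A *block* is a random sequence $v_1,\dots,v_j$, where $v_u$ is drawn from $\pi$ conditioned on
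$$\sum_{u'<u}c(v_{u'},v_u)<1.$$
By Markov's inequality and Lemma 2.4(b), the condition fails with probability at most $(j-1)p_\sigma\le\delta$. So the law of each entry, given the past, is at most $\pi/(1-\delta)$. A block spans no edge, and $\sum_{u'<u}\Phi(v_{u'},v_u)\le b$ for each $u$.

Let $\Gamma=(v_1,\dots,v_J)$ consist of $b$ independent blocks, so that $J=bj$. We call its entries *probes*. Define
$$O=\Big\{x\in X:\sum_{i=1}^Jc(x,v_i)>(1+11\delta)pJ\Big\}.$$
Obtain $X_\Gamma$ from $X$ by deleting $O$ and every vertex joined to a probe by an exposed edge. Put $\sigma_\Gamma=(X_\Gamma,\mathcal U)$.

**Lemma 2.5.** $\mathbb E\,F(\sigma_\Gamma)\ge F(\sigma)-3\delta jL$.

**Proof.** Let $a_i(x)$ be the probability, given the earlier probes, that $v_i\in N_H(x)$. Since exposed edges require $p\le\delta$, we have $a_i(x)\le2\delta$. Set
$$Y_x=\prod_{i=1}^J\frac{\mathbf 1[v_i\notin N_H(x)]}{1-a_i(x)},\qquad w'_x=w_xY_x .$$
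Each factor has conditional mean one, so $\mathbb EY_x=1$. The restriction of $w'$ to $X\setminus O$ is supported on $X_\Gamma$. We estimate $f$ at this vector in three steps.

*The first sum in $f$.* If $Y_x\ne0$, then $0\le\ln Y_x\le2J\pi(N_H(x))$. Passing from $w$ to $w'$ therefore loses, in expectation,
$$\sum_xw_x\mathbb E[Y_x\ln Y_x]\le2J\sum_v\pi_v\,w(N_H(v))\le\frac{2J(\delta L+1)}b=2j(\delta L+1).$$

*The quadratic term.* Let $h_{xy}=\pi(N_H(x)\cap N_H(y))$. The product of the $i$-th factors of $Y_x$ and $Y_y$ has conditional mean at most $1+2h_{xy}$.

If $h_{xy}>0$, then $p\le\delta$, so $j\le3\delta/(2p)$. As $h_{xy}\le2p$, this gives $2Jh_{xy}\le b$. Hence in all cases
$$\mathbb E[Y_xY_y]\le e^{2Jh_{xy}}\le1+RJh_{xy}.$$
By Lemma 2.4(c), the expected increase in $\frac12w^TMw$ is at most
$$\frac{RJ}2\sum_{x,y}w_xw_yM(x,y)h_{xy}\le\frac J2 .$$

*Deleting $O$.* Fix $x$, and reweight the law of $\Gamma$ by the density $Y_x$. Under the new law, each probe has conditional law at most $\pi/(1-3\delta)$. So $c(x,v_i)\in[0,2]$ has conditional mean at most
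$$q:=\frac{p_\sigma}{1-3\delta}\le q_0:=(1+9\delta)p.$$
Put $S=\frac12\sum_ic(x,v_i)$ and $\mu=Jq_0/2\ge\delta b/4$. Under the new law, by convexity of the exponential,
$$\mathbb E\big[(1+\delta)^S-1\big]\le e^{\delta Jq/2}-1\le\frac q{q_0}(e^{\delta\mu}-1).$$
If $x\in O$, then $S>(1+\delta)\mu$. Markov's inequality now gives, under the original law,
$$\mathbb E\big[Y_x\mathbf 1[x\in O]\big]\le\frac q{q_0}\cdot\frac{e^{\delta\mu}-1}{(1+\delta)^{(1+\delta)\mu}-1}\le\frac q{q_0}e^{-\delta^2\mu/3}\le\frac q{q_0}L^{-2}.$$
Since $q|w|\le L$, it follows that $\mathbb E\,w'(O)\le1/(pL)$.

Whenever $w'_x\ne0$, we have $w'_x\ge w_x$. So by Lemma 2.4(a), deleting $O$ lowers $f$ by at most $(\delta L+2)w'(O)$. In expectation this is at most $1/p$.

The three losses total at most $2j(\delta L+1)+J/2+1/p\le3\delta jL$. The term $-|X|/d$ can only increase. ∎

## 3 Lower bounds on the profile

Let $\psi:[0,\infty)\to[0,\infty)$ be the piecewise linear function with
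$$\psi(u)=\max(0,\,L-u\ln r)\quad\text{for integers }u\ge0.$$
It is convex and nonincreasing, and its slopes are at least $-\ln r$. Also $\psi(u)\ge L-u\ln r$ for all real $u\ge0$.

The next lemma is the main step. It compares counts for two different sizes.

**Lemma 3.1.** *Let $\sigma$ be good, and let $k\le2t/p$ be a nonnegative integer. There is a state $\sigma'\preceq\sigma$ with $F(\sigma')\ge F(\sigma)-6\delta jL$ and*
$$\ln Z_{k+j}(\sigma)\ge\ln Z_k(\sigma')+j\big(\psi(pk)-31\delta L\big).$$

**Proof.** *Step 1: giving positive weight to edges inside patches.* Put $\zeta=\gamma R^{-13}/(4r)$, so that $\ln(1/\zeta)\le(1+\delta)\ln r$. Let $W=\bar Ee^{-\Phi}$ and
$$W'(x,y)=W(x,y)-\zeta\,m(x,y)\big(r\bar E(x,y)-1\big).$$
On edges, $W'=\zeta m$. On all other pairs, including the diagonal,
$$W'\ge e^{-\Phi}-\frac{\gamma\Phi}4\ge e^{-(1+\gamma)\Phi}.$$
In particular $W'\ge0$. The Motzkin–Straus inequality, applied in each patch, shows that $\nu^T(W-W')\nu\ge0$ for all $\nu\ge0$. By Lemmas 2.1 and 2.2,
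$$e^{1/p}Z_{k+j}(\sigma)\ge P_{k+j}((1+\gamma)\lambda,W').$$

Expand $(1+\gamma)\lambda=\lambda+\gamma\lambda$. Keep only the terms with at most $k$ entries of the first kind and at most $j$ of the second. This yields
$$e^{1/p}Z_{k+j}(\sigma)\ge\sum_{\mathbf a}\operatorname{wt}(\mathbf a)\,S(\mathbf a).\tag{3.1}$$
Here $\mathbf a$ ranges over tuples from $X$ of length at most $k$, and $\operatorname{wt}(\mathbf a)$ is the contribution of $\mathbf a$ to $P_k(\lambda,\bar Ee^{-(1+\gamma)\Phi})$. The other factor is
$$S(\mathbf a)=P_j(z,W'),\qquad z_v=\gamma\lambda_v\prod_{a\in\mathbf a}W'(a,v).$$
Sums and products over $\mathbf a$ count its entries with multiplicity.

*Step 2: estimating $S(\mathbf a)$ with one block.* Put
$$y(v)=\frac{e^{-2b}z_v}{2j\pi_v}.$$
We claim that a random block $B$ satisfies
$$\mathbb E\prod_{v\in B}(1+y(v))\le S(\mathbf a).\tag{3.2}$$
Expand the product over subsets of the $j$ positions. There are at most $j^i/i!$ subsets of size $i$. Such a subset takes the value $(x_1,\dots,x_i)$ with probability at most $\prod_u2\pi_{x_u}$. Every value that it can take satisfies $\prod_{u<u'}W'(x_u,x_{u'})\ge e^{-2bi}$. These three facts give (3.2).

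*Step 3: tuples that survive the probes.* Suppose all entries of $\mathbf a$ lie in $X_\Gamma$. For a probe $v$, let
$$e_v=\sum_{a\in\mathbf a}E(a,v),\qquad c_v=\sum_{a\in\mathbf a}c(a,v).$$
Then $e_v$ is an integer and $e_v\le c_v$. Every edge from $v$ to $\mathbf a$ lies in a patch, so it has $W'$-weight at least $\zeta$.

Lemma 2.4 gives $j\pi_v\le\rho\lambda_v$. Hence
$$y(v)\ge\frac{\gamma e^{-2b}}{2\rho}\,\zeta^{e_v}e^{-2bc_v}\ge\exp\big(L-e_v\ln r-2\delta L-2\delta c_v\ln r\big).$$
Now use $\ln(1+y)\ge\max(0,\ln y)$, the integrality of $e_v$, and the monotonicity of $\psi$. We obtain
$$\ln(1+y(v))\ge\psi(c_v)-2\delta c_v\ln r-2\delta L.\tag{3.3}$$

No entry of $\mathbf a$ lies in $O$. So in at least one of the $b$ blocks, the mean of $c_v$ is at most $(1+11\delta)pk$. The right side of (3.3) is convex and nonincreasing in $c_v$, and $pk\ln r\le2L$. For that block, therefore,
$$\prod_{v\in B}(1+y(v))\ge e^g,\qquad\text{where }g=j\big(\psi(pk)-30\delta L\big).$$

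Summing (3.2) over the blocks gives, for every $\mathbf a$,
$$b\,S(\mathbf a)\ge e^g\Pr[\text{all entries of }\mathbf a\text{ lie in }X_\Gamma].$$
Substitute this in (3.1) and apply Lemma 2.2 to $\sigma_\Gamma$. The result is
$$Z_{k+j}(\sigma)\ge\frac{e^{g-2/p}}b\,\mathbb E\,Z_k(\sigma_\Gamma).$$

*Step 4: choosing the probes.* By saturation, $F(\sigma)-F(\sigma_\Gamma)\ge0$. By Lemma 2.5, this difference is at most $6\delta jL$ with probability at least $\frac12$. Among those outcomes, let $\sigma'$ minimize $Z_k(\sigma_\Gamma)$. Then $\mathbb EZ_k(\sigma_\Gamma)\ge Z_k(\sigma')/2$. Since $\ln(2b)+2/p\le\delta jL$, the lemma follows. ∎

The counts $Z_k$ include tuples with repeated entries. To extract sets of the required size, we apply Lemma 3.1 at a state where passing to $\sigma'$ cannot lower the count by much.

**Proposition 3.2.** *Let $k\le2t/p$ be a nonnegative integer with $\psi(pk)\ge40\delta L$. Then $\alpha(G)>k$, and*
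$$\ln i_k(G)\ge kL-\tfrac12pk^2\ln r-31\delta kL-6L/p.$$

**Proof.** Choose $\sigma\preceq\sigma_0$ minimizing $\ln Z_k(\sigma)-F(\sigma)$. Since $Z_k$ is monotone, $\sigma$ is saturated. Lemmas 2.2 and 2.3 give
$$F(\sigma)\ge F(\sigma_0)-\frac{5tL}p\ge(1-2\delta)F_*,$$
so $\sigma$ is good.

Take $\sigma'$ from Lemma 3.1. By the choice of $\sigma$, we have $\ln Z_k(\sigma')\ge\ln Z_k(\sigma)-6\delta jL$. Also $k+1\le3t/p\le\delta jL$. Therefore
$$Z_{k+j}(\sigma)\ge e^{3\delta jL}Z_k(\sigma)\ge2^{k+1}Z_k(\sigma).\tag{3.4}$$

The tuples whose set of entries is a given independent set $I$ contribute to $Z_{k+j}(\sigma)$ at most
$$\prod_{x\in I}(e^{\lambda_x}-1)\prod_{\{x,y\}\subseteq I}e^{-\Phi(x,y)}\le2^{|I|}\prod_{x\in I}\lambda_x\prod_{\{x,y\}\subseteq I}e^{-\Phi(x,y)},$$
where the pairs have $x\ne y$. Hence the sets with $|I|\le k$ contribute at most $2^kZ_k(\sigma)$. By (3.4), the sets with $k<|I|\le k+j$ contribute at least $2^kZ_k(\sigma)$. In particular, $\alpha(G)>k$.

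There are at most $i_k(G)(en/j)^j$ such sets, and each contributes at most $2^{k+j}$. As $n/j\le2d/\delta$, we conclude that
$$\ln i_k(G)\ge\ln Z_k(\sigma)-2jL.\tag{3.5}$$

It remains to bound $Z_k(\sigma)$. Starting at $\sigma$, apply Lemma 3.1 successively with $k-j,\,k-2j,\dots$ in place of $k$, for $\lfloor k/j\rfloor$ steps. After each step, replace $\sigma'$ by a state $\preceq\sigma'$ of maximum potential. The new state is saturated, and its counts are no larger.

The total loss of potential is at most $6\delta kL\le\delta F_*$, so all these states are good. Since $\psi$ is nonincreasing and at most $L$,
$$\ln Z_k(\sigma)\ge\sum_{i=1}^{\lfloor k/j\rfloor}j\psi(p(k-ij))-31\delta kL\ge\int_0^k(L-pu\ln r)\,du-jL-31\delta kL.$$
Combine this with (3.5) and $j\le2/p$. ∎

**Proof of Theorem 1.1.** Let $s=\lceil(1-\epsilon)t\rceil$, so $s\le2t$, and let $k=\lfloor(s-\epsilon)/p\rfloor$. Then
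$$\psi(pk)\ge\psi(s-\epsilon)\ge\epsilon\,\psi(s-1)\ge\epsilon^2L.$$
Take $\delta\le\epsilon^2/40$. Proposition 3.2 gives $\alpha(G)\ge k+1>(s-\epsilon)n/d$. ∎

**Proof of Theorem 1.2.** Here $\psi(pk)\ge(1-x)L\ge\epsilon L$. Take $\delta\le\epsilon/100$. Proposition 3.2 gives
$$\ln i_k(G)\ge\Big(x-\frac{x^2}2-31\delta-\frac6t\Big)QL,$$
and $t\ge C$. ∎

**Proof of Corollary 1.4.** The lower bound is Theorem 1.1 with $\epsilon$ small. For the upper bound, Bradač's theorem gives $R(s+2,\lfloor d^\gamma\rfloor)>d$ for large $d$, because $\gamma(s+1)>1$. So there is a graph on $\lfloor d\rfloor$ vertices with clique number below $d^\gamma$ and independence number at most $s+1$. Take disjoint copies of it. ∎

## 4 Extremal graphs and their profile

Both of our constructions are obtained by sampling. We bound their clique numbers with the following lemma.

**Lemma 4.1.** *Let $z_1,\dots,z_N$ be independent samples from a finite probability space. Define a graph on $\{1,\dots,N\}$ in which adjacency of $i<i'$ is determined by the ordered pair $(z_i,z_{i'})$.*

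*Suppose that, for each sequence of points forming a clique, the points that extend it are classified as* shrinking *or* exceptional. *Suppose that the exceptional points have probability at most $1/N$, and that no clique has more than $h$ shrinking steps. Then $\Pr[\omega\ge u]\le N^he^{-u}$ for every integer $u\ge15$.*

**Proof.** Choose the $u$ indices and then the shrinking positions. The expected number of cliques of size $u$ is at most
$$\binom Nu2^uN^{h-u}\le N^h(2e/u)^u\le N^he^{-u}.\qquad∎$$

The next graph is a variant of the one in [Br]. We include the proof because we need its whole profile.

**Lemma 4.2.** *Let $\delta>0$ be small, and let $(\ln d)^C\le r\le d^{1/C}$ with $C$ large in terms of $\delta$. There is a graph $G_1$ on $\lfloor d\rfloor$ vertices with $\omega(G_1)\le r/2$, $\alpha(G_1)\le(1+\delta)t$, and*
$$i_u(G_1)\le e^5d^ur^{-(1-\delta)\binom u2}\quad\text{for all }u.$$
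*In particular, $\ln i(G_1)\le(\frac12+\delta)t\ln d$.*

**Proof.** Let $L=\ln d$ and $N=\lfloor d\rfloor$. Choose a power of two $q$ with
$$\frac r{44L^2}<q\le\frac r{22L^2},$$
and put $D=\lceil\log_q(16N)\rceil+2$. Then $q\ge r^{1-\delta}$, $D\le(1+\delta)t$ and $\ln q^D\le5L$.

Sample $N$ independent pairs $(f_i,g_i)\in\mathbb F_q^D\times\mathbb F_q^D$, each uniform subject to $f_i\cdot g_i\ne0$. This condition has probability at least $\frac14$. For $i<i'$, join $i$ and $i'$ when $f_i\cdot g_{i'}\ne0$.

*Independent sets.* On an independent set, the matrix $(f_i\cdot g_{i'})$ is triangular with nonzero diagonal. So its vectors $f_i$ are linearly independent, and $\alpha\le D$.

It also follows that $u$ given vertices are independent with probability at most $4^uq^{-\binom u2}$. Thus
$$\mathbb E\sum_ui_u\,d^{-u}q^{\binom u2}\le e^4.$$
By Markov's inequality, the bounds on $i_u$ all hold with probability at least $1-1/e$.

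*Cliques.* Given a clique, let $\mathcal B$ be the set of projective points orthogonal to none of its vectors $f_i$. A pair $(f,g)$ extends the clique only if $g$ represents a point of $\mathcal B$. Call the pair shrinking if $f$ is orthogonal to at least $|\mathcal B|/(2q)$ points of $\mathcal B$.

The set $\mathcal B$ stays nonempty, since it contains the point represented by the most recent $g$. So a clique has at most $2q\ln q^D\le10qL$ shrinking steps.

For uniform $f$, orthogonality to distinct projective points gives pairwise independent events. By Chebyshev's inequality, the exceptional pairs have probability at most
$$4\cdot\frac{4q}{|\mathcal B|}\cdot\frac{q|\mathcal B|}{q^D}=16q^{2-D}\le\frac1N.$$
Lemma 4.1 gives $\omega\le11qL^2\le r/2$ with probability more than $\frac12$. So a graph with all the required properties exists.

The last assertion follows by maximizing the bound on $i_u$ over $u\le2t$, using $t\ge C$. ∎

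**Proof of Theorem 1.3.** Take the disjoint union of $m=\lceil n/\lfloor d\rfloor\rceil$ copies of $G_1$, and delete vertices until $n$ remain. We have $m\le(1+\delta)n/d$. The resulting graph $G$ is an $(n,d,r)$-graph with $\alpha(G)\le(1+\delta)^2Q$.

Let $k=xQ$. We may assume $x\le2$. There are at most $2^{k+m}$ ways to write $k=u_1+\dots+u_m$, and each satisfies
$$\sum_i\binom{u_i}2\ge\frac{k^2}{2m}-\frac k2.$$
Hence
$$\ln i_k(G)\le k+6m+k\ln d-(1-\delta)\Big(\frac{k^2}{2m}-\frac k2\Big)\ln r\le\Big(x-\frac{x^2}2+O(\delta)\Big)Q\ln d.$$
Take $\delta$ small in terms of $\epsilon$. ∎

## 5 The average size of an independent set

For the upper bound in Theorem 1.5 we need a graph with small cliques that has nearly as many independent sets as its independence number allows.

**Lemma 5.1.** *For $0<\epsilon\le\frac1{10}$ there is $C_0$ with the following property. For every large $N$, there are a graph $G_2$ on $N$ vertices and an integer $k\ge\frac{\ln N}{C_0\ln\ln N}$ such that*
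$$\omega(G_2)\le(\ln N)^{C_0},\qquad\alpha(G_2)\le(1+3\epsilon)k,\qquad i(G_2)\ge N^{(1-2\epsilon)k}.$$

**Proof.** Put $\Lambda=\ln N$. Choose $c>0$ such that, for all large $k$, a sum of $k$ random signs has square at most $\epsilon k$ with probability at least $c$. Set
$$k=\lfloor c'\Lambda/\ln\Lambda\rfloor,\qquad D=\lceil4\epsilon^{-2}k^2\ln k\rceil,$$
where $c'>0$ is a constant small enough that $c^D\ge N^{-\epsilon k}$.

Sample $N$ uniform vectors from $\{\pm1\}^D$. Two vertices are *nonadjacent* when their inner product is at most $-(1-2\epsilon)D/k$.

*The independence number.* The sum of the vectors in an independent set of size $u$ has squared length at most $uD-u(u-1)(1-2\epsilon)D/k$. So $u\le1+k/(1-2\epsilon)\le(1+3\epsilon)k$.

*The number of independent sets.* Fix $k$ vertices. With probability at least $c^D$, every coordinate of the sum of their vectors has square at most $\epsilon k$.

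Conditioned on this, the coordinates remain independent. In each coordinate, the product of two of the vectors has mean at most $-(1-\epsilon)/k$. By Hoeffding's inequality, a given pair is then adjacent with probability at most $e^{-\epsilon^2D/(2k^2)}\le k^{-2}$.

Thus the expected fraction of $k$-sets that are independent is at least $N^{-\epsilon k}/2$. With probability at least $N^{-\epsilon k}/4$, this fraction is at least $N^{-\epsilon k}/4$. In that case $i(G_2)\ge N^{(1-2\epsilon)k}$.

*Cliques.* Let $S,S'\subseteq\{\pm1\}^D$ have measure at least $1/N$, and let $(x,y)$ be uniform in $S\times S'$. Put $\rho=\tau/k$ for a large constant $\tau$, and let
$$\ell_\rho=\prod_i(1-\rho x_iy_i).$$
The hypercontractive inequalities, applied to $S$ and $-S'$, give
$$e^{-4\rho\Lambda}\le\mathbb E\ell_\rho\le e^{2\rho\Lambda}.$$
Since $\ell_\rho^2=(1+\rho^2)^D\ell_{2\rho/(1+\rho^2)}$, they also give $\mathbb E\ell_\rho^2\le e^{\rho^2D+4\rho\Lambda}$.

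For an adjacent pair,
$$\ln\ell_\rho=\frac D2\ln(1-\rho^2)-\langle x,y\rangle\operatorname{artanh}\rho\le-\Big(\frac{\tau^2}2-2\tau\Big)\frac D{k^2}.$$
Both $D/k^2$ and $\Lambda/k$ are $\Theta(\ln\Lambda)$. So for large $\tau$, adjacent pairs have $\ell_\rho\le\frac12e^{-4\rho\Lambda}$. By the Cauchy–Schwarz inequality, $x$ and $y$ are nonadjacent with probability at least
$$\theta:=\tfrac14e^{-12\rho\Lambda-\rho^2D}\ge\Lambda^{-O(1)}.$$

Given a clique, let $S$ be the set of vectors adjacent to all its members. If $S$ has measure below $1/N$, declare every extension exceptional. Otherwise, call an extension shrinking if it is nonadjacent to at least a $\theta$ fraction of $S$. By the previous paragraph, the remaining extensions have measure below $1/N$.

A clique has at most $h=\Lambda/\theta+1$ shrinking steps. By Lemma 4.1, $\omega(G_2)\le\Lambda(h+k)$ except with probability at most $N^{-k}$. This is less than $N^{-\epsilon k}/4$, so all three properties hold together for some outcome. ∎

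**Proof of Theorem 1.5.** For the lower bound, Theorem 1.2 with a smaller $\epsilon$ gives $\ln i(G)\ge(\frac12-\frac\epsilon2)Q\ln d$. Subadditivity of entropy, applied to a uniformly random independent set, gives
$$\ln i(G)\le A(G)\ln\frac{en}{A(G)}.$$
If $A(G)\le(\frac12-\epsilon)Q$, the right side is at most $(\frac12-\epsilon)Q\ln d$, because $t\ge C$. This is a contradiction.

For the upper bound, take $G_2$ and $k$ from Lemma 5.1 with $N=\lfloor\epsilon d/2\rfloor$. For $C$ large, we have $\omega(G_2)\le r/2$ and $t\le\epsilon k$.

Let $G_1'$ be an induced subgraph on $\lfloor(1-\epsilon)d\rfloor$ vertices of the graph of Lemma 4.2, with $\delta=\epsilon$. Take $m=\lfloor2(1-6\epsilon)k/t\rfloor$ disjoint copies of $G_1'$, and join all their vertices to all vertices of $G_2$. The resulting graph $G$ has clique number at most $r$ and average degree at most $(1-\epsilon)d+2N\le d$. It also satisfies
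$$Q\ge(1-2\epsilon)mt\ge(2-O(\epsilon))k.$$

An independent set of $G$ lies either in $G_2$ or in the union of the copies. There are at least $d^{(1-3\epsilon)k}$ sets of the first kind. There are at most
$$d^{(1/2+\epsilon)tm}\le d^{(1-4\epsilon)k}$$
sets of the second kind. Consequently,
$$A(G)\le(1+3\epsilon)k+nd^{-\epsilon k}\le\big(\tfrac12+O(\epsilon)\big)Q.$$
Taking disjoint copies of $G$ preserves the ratio $A(G)/Q$. Rescaling $\epsilon$ completes the proof. ∎

## 6 The maximum and the average in 2-colorings

**Proof of Theorem 1.6.** Take $G_2$, $N$, $k$ and $C_0$ from Lemma 5.1. Set
$$T=\lceil(\ln N)^{C_0+1}\rceil,\qquad u=\lfloor(1-3\epsilon)Tk\log N\rfloor.$$
Let the red graph be the disjoint union of $T$ copies of $G_2$ and a clique of size $u$. Color all other pairs blue. The number of vertices is $n=N^{1+o(1)}$.

There are at least $N^{(1-2\epsilon)Tk}$ blue complete subgraphs, each of size at most $(1+3\epsilon)Tk+1$. The number of red complete subgraphs is at most
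$$2^u+T(N+1)^{\omega(G_2)}\le2^{u+1}\le2N^{(1-3\epsilon)Tk}.$$
So the red ones contribute $o(1)$ to the average size, which is therefore at most $(1+4\epsilon)Tk$. The maximum size is at least $u$. The ratio is at least $(1-O(\epsilon))\log n$, and rescaling $\epsilon$ completes the proof. ∎

## References

[AEKS] M. Ajtai, P. Erdős, J. Komlós and E. Szemerédi. On Turán's theorem for sparse graphs. *Combinatorica* 1 (1981).

[Al] N. Alon. Independence numbers of locally sparse graphs and a Ramsey type problem. *Random Structures & Algorithms* 9 (1996).

[AR] N. Alon and V. Rödl. Sharp bounds for some multicolor Ramsey numbers. *Combinatorica* 25 (2005).

[BGG] N. Bansal, A. Gupta and G. Guruganesh. On the Lovász theta function for independent sets in sparse graphs. STOC 2015; arXiv:1504.04767.

[BKNP] M. Bonamy, T. Kelly, P. Nelson and L. Postle. Bounding χ by a fraction of Δ for graphs without large cliques. arXiv:1803.01051.

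[Br] D. Bradač. Off-diagonal Ramsey numbers. arXiv:2605.28793.

[CGMS] M. Campos, S. Griffiths, R. Morris and J. Sahasrabudhe. An exponential improvement for diagonal Ramsey. *Annals of Mathematics* 203 (2026).

[DDMNS] E. Davies, A. Dhawan, A. Methuku, H. Nguyen and J. Seo. Fractional colorings of $K_r$-free graphs with local demands. arXiv:2611.04297.

[DJPR] E. Davies, M. Jenssen, W. Perkins and B. Roberts. On the average size of independent sets in triangle-free graphs. *Proc. Amer. Math. Soc.* 146 (2018).

[DKPS] E. Davies, R. J. Kang, F. Pirot and J.-S. Sereni. Graph structure via local occupancy. arXiv:2003.14361.

[EHSSS] P. Erdős, A. Hajnal, M. Simonovits, V. T. Sós and E. Szemerédi. Turán–Ramsey theorems and $K_p$-independence numbers. *Combin. Probab. Comput.* 3 (1994).

[Fa] S. Fajtlowicz. On the size of independent sets in graphs. *Congressus Numerantium* 21 (1978).

[FKK] U. Feige, A. Kenyon and S. Kogan. On the profile of multiplicities of complete subgraphs. arXiv:1703.09682.

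[Jo] A. Johansson. Asymptotic choice number for triangle free graphs. DIMACS technical report, 1996.

[KNRS] Y. Kohayakawa, B. Nagle, V. Rödl and M. Schacht. Weak hypergraph regularity and linear hypergraphs. *J. Combin. Theory Ser. B* 100 (2010).

[MS] T. S. Motzkin and E. G. Straus. Maxima for graphs and a new proof of a theorem of Turán. *Canad. J. Math.* 17 (1965).

[MSt] A. Martinsson and R. Steiner. Random independent sets in triangle-free graphs. *Forum of Mathematics, Sigma* (2025).

[MSX] J. Ma, W. Shen and S. Xie. An exponential improvement for Ramsey lower bounds. arXiv:2507.12926.

[OAI] OpenAI. A logarithmic independence bound for clique-free graphs. Preprint, September 2026, github.com/openai/math.

[OD] R. O'Donnell. *Analysis of Boolean Functions.* Cambridge University Press, 2014.

[Sh] J. B. Shearer. On the independence number of sparse graphs. *Random Structures & Algorithms* 7 (1995).

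[Sz] L. A. Székely. On the number of homogeneous subgraphs of a graph. *Combinatorica* 4 (1984).
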